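\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\AAA}{\mathfrak{a}}
\newcommand{\BBB}{\mathfrak{b}}
\newcommand{\NNN}{\mathfrak{n}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\map}{\mathrm{map}}
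\newcommand{\cone}{\mathrm{cone}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Deformations and homotopy invariance]{Deformations of objects and homotopy invariance for smooth and proper dg categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two classical theorems govern the way in which classes of objects on a smooth projective variety move in families. Along a nilpotent thickening, algebraic $K$-theory changes as cyclic homology does (Goodwillie, McCarthy), and along the affine line it does not change at all (Quillen). In this paper we extend Quillen's theorem to noncommutative geometry: every smooth and proper dg category over a regular ring is $K$-regular. No t-structure and no geometric model is assumed. We deduce this from the first theorem, which we obtain in the same generality by a method of Levy and Sosnilo. As applications, we describe the triangulated hull of the objects that survive an infinitesimal deformation, we show that nilpotent endomorphisms have trace zero, and we compute the zero locus of the characteristic morphism of a two-dimensional Calabi--Yau category.
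\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a commutative ring and let $\AAA$ be a dg category over $k$. A class $c \in HH^2(\AAA)$ acts on the objects of $\AAA$ through the characteristic morphism, giving elements
$$\chi(c)_M \in \Ext^2_{\AAA}(M,M).$$
For derived categories of abelian categories, Lowen proved in \cite{Low} that $\chi(c)_M$ is the obstruction to deforming $M$ in the direction $c$. The objects with vanishing obstruction are in general not closed under cones, and they are hard to describe. It is therefore natural to ask first how the \emph{classes} of objects behave in families.

For a smooth projective variety there are two fundamental answers. Over an infinitesimal base, $K$-theory is controlled by (topological) cyclic homology \cite{G86, DGM}. This underlies the work of Bloch, Esnault and Kerz \cite{BEK} and of Morrow \cite{Mor} on deformations of cycle classes. Over the affine line, $K$-theory is constant \cite{Q}. The first statement is proved by passing to affine open subsets, and the second by d\'evissage in the noetherian abelian category of coherent sheaves.

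The noncommutative analogue of a smooth projective variety is a smooth and proper dg category. Such a category has no affine open subsets, it is not given with a t-structure, and whether it embeds in the derived category of a smooth projective variety is a question of Orlov \cite{Orl}. Our main result is that Quillen's theorem holds for it nevertheless. We write $K$ for nonconnective $K$-theory, $NK(\AAA)$ for the cofibre of $K(\AAA) \to K(\AAA[t])$, and $KH$ for Weibel's homotopy $K$-theory \cite{W89}.

\begin{theorem}\label{mainintro}
Let $\AAA$ be a smooth and proper dg category over a commutative ring $k$. For every dg category $\BBB$ over $k$ with $NK(\BBB) = 0$, we have $NK(\AAA \otimes_k \BBB) = 0$. In particular, if $k$ is regular noetherian, then $\AAA$ is $K$-regular: the maps
$$K(\AAA) \lra K(\AAA[t_1, \dots, t_n]) \qquad \text{and} \qquad K(\AAA) \lra KH(\AAA)$$
are equivalences.
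\end{theorem}

As far as we know this is new already over $\mathbb{C}$, and already for $K_0$. The earlier cases known to us, such as admissible subcategories of regular projective schemes, all rest on d\'evissage in a noetherian abelian category. We use deformation theory instead, in the following form.

\begin{theorem}\label{defintro}
Let $I$ be a nilpotent ideal in a commutative ring $R$, let $\AAA$ be a smooth and proper dg category over $R$, and put $\AAA_0 = \AAA \otimes_R R/I$. The cyclotomic trace induces an equivalence
$$K(\AAA) \simeq K(\AAA_0) \times_{TC(\AAA_0)} TC(\AAA).$$
An object of $\AAA_0$ lies in the triangulated subcategory generated by the deformable objects if and only if the image of its class in $TC_0(\AAA_0)$ lifts to $TC_0(\AAA)$.
\end{theorem}

Over a number field, the lifting condition says that the Chern character stays in the Hodge filtration (Corollary \ref{hodge}). Theorem \ref{mainintro} gives information on the obstructions of individual objects as well. It implies that the trace in $HH_0(\AAA)$ of a nilpotent endomorphism is zero, a dg version of a theorem of Lenzing \cite{Len}. For a two-dimensional Calabi--Yau category, it follows that the vanishing of $\chi(c)_M$ depends only on the Chern characters of the indecomposable summands of $M$ (Corollary \ref{cy}).

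The proofs take place in the category of localizing motives. In \S\ref{parres} we show that the motive of $\AAA$ is built from motives of connective dg algebras, which yields Theorem \ref{defintro}. The method of that section is due to Levy and Sosnilo \cite{LS}, who used it to extend trace methods to their ``$c$-categories''. We give a short direct version of it for smooth and proper categories.

Let $L$ be the reduced motive of the affine line. In \S\ref{parline} we compute morphisms out of $L$ as the relative $K$-theory of truncated polynomial algebras. This description is due to Efimov \cite{Ef}, and it is linked to $TR$ by work of Hesselholt \cite{H} and McCandless \cite{McC}. We include proofs of what we use.

The new step is in \S\ref{parmain}. We attach copies of $L$ to $L \otimes \AAA$ until its topological Hochschild homology is highly connective. Duality then shows that $L \otimes \AAA$ is a direct summand of the cells we have attached. Behind this argument is the idea, going back to Stienstra and Weibel \cite{St, W81}, that $NK$ is a continuous module over the Witt vectors.

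Another familiar consequence of d\'evissage is the vanishing of negative $K$-groups. Its noncommutative version is usually attributed to Kontsevich.

\begin{question}
Is $K_n(\AAA) = 0$ for $n < 0$ when $\AAA$ is smooth and proper over a field?
\end{question}

We do not answer this question. By Theorem \ref{mainintro} it is equivalent to the same question for $KH$.

\section{Motives and traces}

In this section we fix notation, state the results that we take from the literature, and introduce the class of motives to which trace methods apply.

\subsection{A word on conventions}

All dg categories are small, $k$-linear and considered up to Morita equivalence. We identify a dg category or a dg algebra with its category of perfect modules. Tensor products are derived.

Complexes are graded cohomologically, and $D^{\leq n}$ stands for the dg modules whose cohomology vanishes in degrees greater than $n$. A dg algebra is \emph{connective} if it lies in $D^{\leq 0}$. A spectrum is \emph{$j$-connective} if its homotopy groups vanish in degrees less than $j$. A dg category is \emph{smooth and proper} if it is Morita equivalent to a dg algebra $B$ which is perfect both over $k$ and over $B\op \otimes_k B$ (see \cite{TV}).

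\subsection{Localizing motives}

We use the following facts \cite{BGT, CT1, CT2, HSS}. There is a presentable stable closed symmetric monoidal $\infty$-category $\Mot(k)$, with unit $\one$, and a symmetric monoidal functor $U$ from dg categories to $\Mot(k)$, such that:
\begin{enumerate}
\item $U$ preserves filtered colimits and sends exact sequences of dg categories to cofibre sequences. Functors with these two properties, with values in a presentable stable $\infty$-category, are equivalent via $U$ to colimit preserving functors on $\Mot(k)$.
\item The unit is compact, and the mapping spectrum $\map(\one, U(\AAA))$ is $K(\AAA)$.
\item If $\AAA$ is smooth and proper, then $U(\AAA)$ is dualizable with dual $U(\AAA\op)$.
\end{enumerate}
We put $K(X) = \map(\one, X)$ for every motive $X$. The functor $K$ preserves colimits. Define $L$ by the decomposition
$$U(k[t]) = \one \oplus L.$$
Then $NK(\BBB) = K(L \otimes U(\BBB))$.

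\subsection{The cyclotomic trace}

Topological Hochschild homology, taken over the sphere spectrum, extends by (1) to a colimit preserving functor $THH$ from $\Mot(k)$ to cyclotomic spectra \cite{BGT, NS}. On underlying spectra,
\begin{equation}\label{kunneth}
THH(X \otimes Y) \simeq THH(X) \otimes_{THH(k)} THH(Y).
\end{equation}
Since $THH(k)$ is connective, connectivities add up in \eqref{kunneth}.

For a bounded below cyclotomic spectrum $T$ we have, by \cite{NS},
\begin{equation}\label{nsformula}
TC(T) = \mathrm{fib}\Big(\varphi - \mathrm{can}: T^{h\T} \lra \prod_p (T^{tC_p})^{h\T}\Big),
\end{equation}
and the target is the profinite completion of $T^{t\T}$.

The cyclotomic trace is adjoint to a natural map of cyclotomic spectra $K^{\mathrm{triv}} \to THH$. By (1) it therefore extends to a natural map $K(X) \to TC(THH(X))$ for all motives $X$. Its fibre $\Kinf$ is an exact functor on $\Mot(k)$.

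\begin{theorem}[Dundas, Goodwillie, McCarthy \cite{DGM}; see also \cite{LT}]\label{dgm}
Let $A \to A'$ be a morphism of connective ring spectra which on $\pi_0$ is surjective with nilpotent kernel. Then $\Kinf(A) \to \Kinf(A')$ is an equivalence.
\end{theorem}

\subsection{Motives of connective type}

\begin{definition}
Let $\Con(k) \subset \Mot(k)$ be the thick subcategory generated by the motives of connective dg algebras.
\end{definition}

\begin{lemma}\label{con}
\begin{enumerate}
\item $\Con(k)$ is closed under tensor products, and $THH(X)$ is bounded below for $X \in \Con(k)$.
\item Let $R \to R'$ be a surjection of commutative $k$-algebras with nilpotent kernel. For $X \in \Con(k)$, the map $\Kinf(X \otimes U(R)) \to \Kinf(X \otimes U(R'))$ is an equivalence.
\item Every direct sum of copies of $L$ lies in $\Con(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check (1) and (2) on generators. There (1) is clear and (2) is Theorem \ref{dgm}.

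For (3), let $S$ be a set and let $A$ be the $k$-algebra obtained by adjoining a unit to $\bigoplus_S k[t]$. The central idempotents of the summands generate a thick subcategory of $\Perf(A)$ with quotient $\Perf(k)$. This subcategory is the filtered union of the finite products of copies of $\Perf(k[t])$. Hence $\bigoplus_S U(k[t])$ is the fibre of $U(A) \to \one$, and it has $\bigoplus_S L$ as a direct summand.
\end{proof}

\section{Resolutions by connective algebras}\label{parres}

The aim of this section is to prove that smooth and proper dg categories have motives of connective type. Following \cite{LS}, we embed a given category in the perfect modules over a large connective algebra, and show that the quotient is closer to being connective.

\subsection{Enough projectives}

Let $B$ be a dg algebra. We call a right $B$-module $M$ \emph{weakly projective} if $\RHom_B(M,N) \in D^{\leq 0}$ for all $N \in D^{\leq 0}$. The module $B$ is weakly projective, and weakly projective modules are closed under extensions. The next lemma is an instance of the weight decompositions of \cite{Bon}.

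\begin{lemma}\label{proj}
If $B \in D^{\leq a}$ for some $a$, then there is a weakly projective module $P \in D^{\leq 0}$ such that $B$ lies in the thick subcategory generated by $P$.
\end{lemma}

\begin{proof}
We prove this for every weakly projective $M \in D^{\leq a}$ in place of $B$, by induction on $a$. For $a \leq 0$ take $P = M$. Let $a \geq 1$.

Put $M_0 = M$. Let $M_{n+1}$ be the cone of a morphism $F_n \to M_n$ which is surjective on cohomology in positive degrees, where $F_n$ is a direct sum of modules $B[-i]$ with $i \geq 1$. The colimit $M_{\infty}$ lies in $D^{\leq 0}$. Put $C_n = \cone(M \to M_n)$ and $C = \cone(M \to M_{\infty})$.

The cone of $C_n \to C_{n+1}$ is $F_n[1]$, which is weakly projective. So for $N \in D^{\leq 0}$, the complexes $\RHom(C_n,N)$ lie in $D^{\leq 0}$, and their transition maps are surjective on $H^0$. By the Milnor sequence, $C$ is weakly projective. Hence so is $M_{\infty}$, being an extension of $C$ by $M$.

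Finally $C \in D^{\leq a-1}$. If $P'$ is a module provided for $C$ by the induction hypothesis, then $P = P' \oplus M_{\infty}$ works for $M$.
\end{proof}

\subsection{The induction}

\begin{definition}
Let $a, d \geq 0$. A dg algebra $B$ has \emph{type $(a,d)$} if $B \in D^{\leq a}$, and $M \otimes_B N \in D^{\leq d}$ for every right module $M \in D^{\leq 0}$ and every left module $N \in D^{\leq 0}$.
\end{definition}

\begin{proposition}\label{type}
If $B$ has type $(a,d)$ for some $a$ and $d$, then $U(B) \in \Con(k)$.
\end{proposition}

\begin{proof}
We use induction on $a + d$. If $a = 0$ then $B$ is connective, so let $a \geq 1$.

Take $P$ as in Lemma \ref{proj}. The algebra $A = \RHom_B(P,P)$ is connective, and $\Perf(A)$ is the thick subcategory generated by $P$. It contains $\Perf(B)$, so there is an exact sequence
\begin{equation}\label{exseq}
\Perf(B) \lra \Perf(A) \lra \Perf(B'),
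\end{equation}
where $B'$ is the endomorphism algebra of $P$ in the quotient. As a complex, $B'$ is the cone of $\colim \RHom_B(P,S) \to A$, where $S$ runs over the perfect modules mapping to $P$. Put $P^{\vee} = \RHom_B(P,B)$. For perfect $S$ we have $\RHom_B(P,S) = S \otimes_B P^{\vee}$, and therefore
$$B' \simeq \cone(P \otimes_B P^{\vee} \lra A).$$
Since $P$ is weakly projective, $P^{\vee} \in D^{\leq a}$. Thus $P \otimes_B P^{\vee} \in D^{\leq a+d}$ and $B' \in D^{\leq a+d-1}$.

The morphism $A \to B'$ is a localization, so $B' \otimes_A B' \simeq B'$. Hence $M \otimes_{B'} N \simeq M \otimes_A N$ for $B'$-modules $M$ and $N$. If both lie in $D^{\leq 0}$, then so does this tensor product, because $A$ is connective.

So $B'$ has type $(a+d-1, 0)$, and $U(B') \in \Con(k)$ by induction. We conclude by \eqref{exseq}.
\end{proof}

\begin{corollary}\label{spcon}
If $\AAA$ is smooth and proper, then $U(\AAA) \in \Con(k)$.
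\end{corollary}

\begin{proof}
Represent $\AAA$ by a dg algebra $B$. It is bounded above, since it is perfect over $k$.

Consider the bimodules $Z$ for which there is a $d$ with $M \otimes_B Z \otimes_B N \in D^{\leq d}$ for all $M, N \in D^{\leq 0}$. They form a thick subcategory. It contains the free bimodule $B \otimes_k B$, for which the tensor product is $M \otimes_k N$. By smoothness it contains $B$. So Proposition \ref{type} applies.
\end{proof}

\section{Morphisms out of the affine line}\label{parline}

In this section we show that for a motive $X$ of connective type, the spectra $\map(L,X)$ and $THH(X)$ have the same connectivity. Throughout we put $A_n = k[s]/(s^n)$.

\subsection{Nilpotent endomorphisms}\label{parnil}

Let $\NNN \subset D(k[s])$ and $\NNN_n \subset D(A_n)$ be the thick subcategories generated by $k$. Thus $\NNN$ is the kernel of $\Perf(k[s]) \to \Perf(k[s,s^{-1}])$. Restriction of scalars gives functors
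$$\Perf(k) = \NNN_1 \lra \NNN_2 \lra \cdots \lra \NNN,$$
and the forgetful functor $\NNN \to \Perf(k)$ splits the composite. Write $U(\NNN) = \one \oplus N$.

\begin{lemma}\label{fund}
We have $L \simeq \Sigma N$.
\end{lemma}

\begin{proof}
With $t = s^{-1}$, there is an exact sequence $\NNN \to \Perf(\mathbb{P}^1_k) \to \Perf(k[t])$. We have $U(\mathbb{P}^1_k) = \one \oplus \one$, where the summands are given by $\mathcal{O}$ and by the structure sheaf of the section $s = 0$. Dividing out the second summand gives a cofibre sequence $N \to \one \to U(k[t])$. Its second arrow is the unit, whose cofibre is $L$.
\end{proof}

We identify $\Perf(A_n) \otimes_k \NNN_m$ with the thick subcategory of $D(A_n \otimes_k A_m)$ generated by $A_n \otimes_k k$.

\begin{lemma}\label{colim}
We have $\NNN = \colim_m \NNN_m$. For fixed $n$ and $m \gg 0$, the $A_n \otimes_k A_m$-module $A_n$ lies in $\Perf(A_n) \otimes_k \NNN_m$.
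\end{lemma}

\begin{proof}
Put $E = A_n[f]$ and $E_m = E/(f^m) = A_n \otimes_k A_m$. Let $M$ and $M'$ be $E$-modules, concentrated in degree zero and killed by $f^r$. For $m \geq r$ there is a triangle $M[1] \to M \otimes_E E_m \to M$. It gives a triangle
$$\RHom_{E_m}(M,M') \lra \RHom_E(M,M') \lra \RHom_{E_m}(M[1],M').$$
The map $M \otimes_E E_{m+r} \to M \otimes_E E_m$ is multiplication by $f^r = 0$ on $H^{-1}$. So the third terms have colimit zero. It follows that $\colim_m D^b(E_m) \to D(E)$ is fully faithful. For $n = 1$ this gives the first claim.

Now view $A_n$ as an $E$-module with $f$ acting as $s$. It is the cone of $f - s$ on $E$, so it is perfect. Since $f^n$ acts as zero, it is a direct summand of $A_n \otimes_E E_n$, and hence it lies in the thick subcategory of $D(E)$ generated by $E/(f)$. This involves finitely many objects and morphisms. By full faithfulness, the same is true in $D^b(E_m)$ for $m \gg 0$.
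\end{proof}

\subsection{Duality with truncated polynomial algebras}

For a motive $X$, let $K(X \otimes A_n, (s))$ denote the fibre of $K(X \otimes U(A_n)) \to K(X)$.

\begin{proposition}[cf.\ \cite{Ef}]\label{dual}
For every $X \in \Mot(k)$ we have
$$\map(L,X) \simeq \Omega \lim_n K(X \otimes A_n, (s)).$$
\end{proposition}

\begin{proof}
The pairings $\NNN_n \otimes_k \Perf(A_n) \to \Perf(k)$, $(M,P) \mapsto M \otimes_{A_n} P$, are compatible with restriction of scalars in $M$ and extension of scalars in $P$. They define a morphism of towers of spectra
$$\alpha_n: K(X \otimes U(A_n)) \lra \map(U(\NNN_n), X).$$

Fix $n$ and choose $m \geq n$ as in Lemma \ref{colim}. The object $A_n$ defines a morphism $\gamma: \one \to U(\NNN_m) \otimes U(A_n)$, and hence a map
$$\beta: \map(U(\NNN_m), X) \lra K(X \otimes U(A_n)), \qquad \phi \longmapsto (\phi \otimes 1)\gamma.$$
The composite $\beta \alpha_m$ is induced by the functor $P \mapsto A_n \otimes_{A_m} P$ from $\Perf(A_m)$ to $\Perf(A_n)$. The composite $\alpha_n \beta$ is induced by the functor $M \mapsto M \otimes_{A_n} A_n$ from $\NNN_n$ to $\NNN_m$, which is restriction of scalars. So both composites are transition maps.

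It follows that $\alpha$ is a pro-isomorphism on each homotopy group, and so an equivalence on limits. By Lemma \ref{colim}, the limit of the right hand tower is $\map(U(\NNN), X)$. Taking fibres over the stage $n = 1$, we obtain $\map(N,X) \simeq \lim_n K(X \otimes A_n, (s))$. Now use Lemma \ref{fund}.
\end{proof}

\subsection{Connectivity}

Let $\Pi_n = \{0, 1, s, \dots, s^{n-1}\}$ be the pointed monoid with $s^n = 0$, so that $A_n = k \otimes \Sph[\Pi_n]$. Grading the cyclic bar construction by the total power of $s$ gives
$$THH(\Sph[\Pi_n]) = \Sph \oplus B_n, \qquad B_n = \bigoplus_{w \geq 1} B_n(w).$$
We need the following standard facts \cite{HM}.
\begin{enumerate}
\item The Frobenius $\varphi_p$ maps $B_n(w)$ to $B_n(pw)^{tC_p}$.
\item For $n > w$ we have $B_n(w) = \Sigma^{\infty}_+(\T/C_w)$, independently of $n$.
\item For fixed $n$, the connectivity of $B_n(w)$ tends to infinity with $w$. Indeed, a $q$-simplex other than the base point has weight at most $(q+1)(n-1)$.
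\end{enumerate}
For a bounded below cyclotomic spectrum $T$, put
$$\Phi(T) = \Omega \lim_n TC(T \otimes B_n).$$
This spectrum is known to be $TR(T)$ \cite{H, McC}. We only use the following property.

\begin{lemma}\label{tr}
$\Phi(T)$ is $j$-connective if and only if $T$ is $j$-connective.
\end{lemma}

\begin{proof}
By (1), the spectra $F_n^w = \bigoplus_{w' \geq w} B_n(w')$ form a decreasing filtration of $B_n$ by cyclotomic spectra, and the Frobenius maps are zero on the subquotients. By (3), the connectivity of $T \otimes F_n^w$ tends to infinity with $w$. So the limits over $w$ of its homotopy fixed points, homotopy orbits and Tate constructions all vanish. By \eqref{nsformula}, $\lim_w TC(T \otimes F_n^w) = 0$.

We may now exchange the limits over $n$ and $w$. By (2), this gives $\Phi(T) = \lim_w \Phi_w$, where
$$\Phi_w = \Omega\, TC(T \otimes B_n/F_n^{w+1}) \qquad \text{for any } n > w.$$
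We have $\Phi_0 = 0$. The fibre of $\Phi_w \to \Phi_{w-1}$ is $\Omega\, TC(Y)$, where $Y = T \otimes \Sigma^{\infty}_+(\T/C_w)$ has zero Frobenius maps. The spectrum $Y^{t\T} \simeq \Sigma T^{tC_w}$ is profinitely complete, because $T$ is bounded below. So \eqref{nsformula} gives
$$TC(Y) = \mathrm{fib}(Y^{h\T} \lra Y^{t\T}) = \Sigma Y_{h\T} = \Sigma T_{hC_w}.$$

Thus $\Phi(T)$ is the limit of a tower with layers $T_{hC_w}$ and with $\Phi_1 = T$. Suppose $T$ is $i$-connective. Then so are all the layers, and the transition maps are surjective on $\pi_i$. Hence $\Phi(T)$ is $i$-connective and $\pi_i\Phi(T) \to \pi_i T$ is surjective. If $T \neq 0$, the lemma follows by taking for $i$ the lowest degree with $\pi_i T \neq 0$. If $T = 0$ there is nothing to prove.
\end{proof}

\begin{corollary}\label{connectivity}
Let $X \in \Con(k)$. Then $\map(L,X)$ is $j$-connective if and only if $THH(X)$ is $j$-connective.
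\end{corollary}

\begin{proof}
We have $THH(X \otimes U(A_n)) \simeq THH(X) \otimes THH(\Sph[\Pi_n])$ as cyclotomic spectra, naturally in $X$ and $n$. Indeed, this holds for dg categories, and both sides preserve colimits in $X$. By Lemma \ref{con}(2), the trace
$$K(X \otimes A_n, (s)) \lra TC(THH(X) \otimes B_n)$$
is an equivalence. So Proposition \ref{dual} gives $\map(L,X) \simeq \Phi(THH(X))$. Since $THH(X)$ is bounded below, Lemma \ref{tr} applies.
\end{proof}

\section{Homotopy invariance}\label{parmain}

We now prove a statement about motives, from which Theorem \ref{mainintro} follows by applying $K$.

\begin{theorem}\label{main}
Let $\AAA$ be a smooth and proper dg category over a commutative ring $k$. Then $L \otimes U(\AAA)$ is a direct summand of a motive which has a finite filtration whose subquotients are shifts of direct sums of copies of $L$.
\end{theorem}

\begin{proof}
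Put $X = L \otimes U(\AAA)$. By Corollary \ref{spcon} and Lemma \ref{con}, both $X$ and $U(\AAA\op)$ lie in $\Con(k)$. Choose integers $i$ and $e$ such that $THH(X)$ is $i$-connective and $THH(\AAA\op)$ is $(-e)$-connective.

We construct morphisms
$$X = X_i \lra X_{i+1} \lra X_{i+2} \lra \cdots$$
in $\Con(k)$ such that $THH(X_j)$ is $j$-connective. Suppose $X_j$ is given. By Corollary \ref{connectivity}, the spectrum $\map(L,X_j)$ is $j$-connective. Let $Z_j$ be the direct sum of copies of $\Sigma^j L$ indexed by the elements of $\pi_j\map(L,X_j)$. Let $X_{j+1}$ be the cofibre of the tautological morphism $Z_j \to X_j$.

By Lemma \ref{con}(3), both $Z_j$ and $X_{j+1}$ lie in $\Con(k)$. The spectrum $THH(L)$ is a summand of $THH(k[t])$, so it is connective. Hence $THH(Z_j)$ is $j$-connective, and by Corollary \ref{connectivity} so is $\map(L,Z_j)$. By construction, the map
$$\pi_j\map(L,Z_j) \lra \pi_j\map(L,X_j)$$
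is surjective. It follows that $\map(L,X_{j+1})$ is $(j+1)$-connective. By the other implication of Corollary \ref{connectivity}, $THH(X_{j+1})$ is $(j+1)$-connective. This completes the construction.

Now fix $j > \max(i,e)$. Since $U(\AAA)$ is dualizable,
$$\map(X, X_j) \simeq \map(L, X_j \otimes U(\AAA\op)).$$
The motive $X_j \otimes U(\AAA\op)$ lies in $\Con(k)$, and by \eqref{kunneth} its $THH$ is $(j-e)$-connective. Corollary \ref{connectivity} therefore gives $\pi_0\map(X,X_j) = 0$.

In particular the morphism $X \to X_j$ is zero, so $X$ is a direct summand of its fibre. This fibre has a finite filtration with subquotients $Z_i, \dots, Z_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainintro}]
The functor $Y \mapsto K(Y \otimes U(\BBB))$ preserves colimits and sends $L$ to $NK(\BBB) = 0$. By Theorem \ref{main} it also sends $L \otimes U(\AAA)$ to zero. This says that $NK(\AAA \otimes_k \BBB) = 0$.

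If $k$ is regular noetherian, then $NK(k[t_1, \dots, t_n]) = 0$ for all $n \geq 0$, by \cite{Q} and the vanishing of the negative $K$-groups of regular rings. So $K(\AAA) \to K(\AAA[t_1, \dots, t_n])$ is an equivalence for all $n$. The simplicial spectrum defining $KH(\AAA)$ is then constant, and $K(\AAA) \simeq KH(\AAA)$.
\end{proof}

\begin{remark}
Neither hypothesis on $\AAA$ can be omitted. Over a field, the algebra $k[\epsilon]$ is proper, and the unit $1 + \epsilon t$ gives a nonzero class in $NK_1$. The free algebra $B$ on a generator of degree $-1$ is smooth. The lowest relative group of $B[t] \to k[t]$ is $K_2(B[t], k[t]) \cong k[t]$, so $NK_2(B) \neq 0$.
\end{remark}

\begin{remark}
In the category of $\mathbb{A}^1$-homotopy motives, the morphisms between smooth and proper dg categories $\AAA$ and $\BBB$ are given by $KH(\AAA\op \otimes_k \BBB)$ \cite{Tab}. So over a regular ring, the passage from $\Mot(k)$ to $\mathbb{A}^1$-homotopy motives is fully faithful on smooth and proper dg categories.
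\end{remark}

\section{Deformations}

In this last section we return to deformations of objects. We first treat their classes, then their individual obstructions, and finally the trivial exact deformation in the sense of \cite{Low}.

\subsection{Deformable objects}

Let $R$, $I$, $\AAA$ and $\AAA_0$ be as in Theorem \ref{defintro}. An object of $\AAA_0$ is \emph{deformable} if it is isomorphic in $H^0(\AAA_0)$ to the reduction of an object of $\AAA$.

\begin{proof}[Proof of Theorem \ref{defintro}]
Apply Corollary \ref{spcon} and Lemma \ref{con}(2) with $k = R$. They give $\Kinf(\AAA) \simeq \Kinf(\AAA_0)$, which is the first claim. In particular, a class in $K_0(\AAA_0)$ lifts to $K_0(\AAA)$ if and only if its trace lifts to $TC_0(\AAA)$.

Let $\mathcal{T} \subset H^0(\AAA_0)$ be the triangulated subcategory generated by the deformable objects. Every object is a direct summand of an object of $\mathcal{T}$. By Thomason's classification of such subcategories \cite[Theorem 2.1]{Th}, an object lies in $\mathcal{T}$ if and only if its class lies in the image of $K_0(\mathcal{T})$. This image is the image of $K_0(\AAA)$.
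\end{proof}

The following corollary is a noncommutative form of the deformational Hodge statements of \cite{BEK, Mor}.

\begin{corollary}\label{hodge}
Let $F$ be a number field and let $R$ be an Artin local $F$-algebra with maximal ideal $I$ and residue field $F$. Take cyclic homology over $F$. Then $HP(\AAA) \simeq HP(\AAA_0)$. A class $v \in K_0(\AAA_0)$ lifts to $K_0(\AAA)$ if and only if its Chern character in $HP_0(\AAA_0) = HP_0(\AAA)$ lies in the image of $HC^-_0(\AAA)$.
\end{corollary}

\begin{proof}
Since $F$ is \'etale over $\Q$, we have $THH = HH(-/F)$ and $TC = HC^-$ on dg categories over $F$. Periodic cyclic homology is invariant under nilpotent extensions of connective dg algebras in characteristic zero \cite{G85}. As in Lemma \ref{con}(2), Corollary \ref{spcon} gives $HP(\AAA) \simeq HP(\AAA_0)$.

The condition on $v$ is clearly necessary. Conversely, suppose $y \in HC^-_0(\AAA)$ maps to the Chern character of $v$. By Kaledin's degeneration theorem \cite{Kal}, the map $HC^-_0(\AAA_0) \to HP_0(\AAA_0)$ is injective. So $y$ lifts the trace of $v$ in $HC^-_0(\AAA_0)$, and Theorem \ref{defintro} applies.
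\end{proof}

\subsection{Traces and the characteristic morphism}

Let $\AAA$ be smooth and proper over a regular noetherian ring $k$. An element $f \in \Ext^i(M,M)$ defines a Hochschild chain of length zero, with class $\tr(f) \in HH_{-i}(\AAA)$. We put $\ch(M) = \tr(1_M)$.

For $c \in HH^d(\AAA)$, the element $\chi(c)_M$ is the component of arity zero of $c$ at $M$ (see \cite{Low}). The cap product with a chain of length zero involves only this component. So, up to sign,
\begin{equation}\label{cap}
c \cap \tr(f) = \tr(\chi(c)_M \circ f).
\end{equation}

\begin{corollary}\label{lenzing}
If $f \in \Ext^0(M,M)$ is nilpotent, then $\tr(f) = 0$ in $HH_0(\AAA)$.
\end{corollary}

\begin{proof}
Let $s$ act on $M$ through a cocycle representing $f$. The resulting $\AAA[s]$-module $(M,f)$ is the cone of $s - f$ on $M[s]$, so it is perfect. It becomes zero when $s$ is inverted, so it lies in $\AAA \otimes_k \NNN$.

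By Lemma \ref{fund} and Theorem \ref{mainintro},
$$K_0(\AAA \otimes_k \NNN) = K_0(\AAA) \oplus NK_1(\AAA) = K_0(\AAA).$$
Hence $(M,f)$ and $(M,0)$ have the same class.

Now consider the homomorphism $K_0(\AAA \otimes_k \NNN) \to HH_0(\AAA)$ which takes the Chern character, caps it with $s \in HH^0$, and applies the forgetful functor. By \eqref{cap}, it sends $(M,f)$ to $\pm\tr(f)$ and $(M,0)$ to zero.
\end{proof}

Suppose now that $k$ is an algebraically closed field. We say that $\AAA$ is \emph{Calabi--Yau of dimension $d$} if it is given with a linear form $\omega$ on $HH_{-d}(\AAA)$ such that the pairings
$$\Ext^i(M,M') \times \Ext^{d-i}(M',M) \lra k, \qquad (f,g) \longmapsto \omega(\tr(gf))$$
are perfect.

\begin{corollary}\label{cy}
Let $\AAA$ be smooth, proper and Calabi--Yau of dimension $d$, and let $c \in HH^d(\AAA)$. Then $\chi(c)_M = 0$ if and only if $\omega(c \cap \ch(M')) = 0$ for every indecomposable direct summand $M'$ of $M$.
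\end{corollary}

\begin{proof}
The element $\chi(c)_M$ is diagonal with respect to any direct sum decomposition, so we may assume that $M$ is indecomposable. By duality and \eqref{cap}, $\chi(c)_M = 0$ if and only if $\omega(c \cap \tr(f)) = 0$ for all $f \in \Ext^0(M,M)$. This algebra is finite dimensional and local, so $f$ is the sum of a scalar $\lambda$ and a nilpotent element. By Corollary \ref{lenzing}, $\tr(f) = \lambda\, \ch(M)$.
\end{proof}

For $d = 2$, this determines exactly which objects have vanishing first order obstruction, in every characteristic and without a stability condition.

\subsection{Exact deformations}

Besides deformations obtained by extension of scalars, Lowen considers in \cite{Low} \emph{exact} deformations, modelled on $D^b(k[\epsilon])$ instead of $\Perf(k[\epsilon])$. The trivial one is $\AAA \otimes_k D^b(k[\epsilon])$. For an abelian category, d\'evissage shows that it has the same $K$-theory as $\AAA$. The same holds in our setting.

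\begin{corollary}
Let $\AAA$ be smooth and proper over a field $k$. For every $n$, the map $K(\AAA) \to K(\AAA \otimes_k D^b(k[s]/(s^n)))$ is an equivalence.
\end{corollary}

\begin{proof}
We have $D^b(A_n) = \NNN_n = \Perf(E)$ with $E = \RHom_{A_n}(k,k)$, and $\Perf(E[t]) = D^b(A_n[t])$. By Quillen's d\'evissage and homotopy invariance \cite{Q}, and the vanishing of the negative $K$-groups of noetherian abelian categories \cite{Sch}, we have $NK(E) = 0$. So $NK(\AAA \otimes_k E) = 0$ by Theorem \ref{mainintro}. Hence the two evaluations $E[t] \to E$ at $t = 0$ and $t = 1$ induce homotopic maps on $K(\AAA \otimes_k -)$.

The cobar model of $E$ has a nonnegative weight grading with $k$ in weight zero. Multiplying the part of weight $w$ by $t^w$ defines a morphism $E \to E[t]$. At $t = 1$ it gives the identity, and at $t = 0$ it gives the projection onto $k$. So $k \to E$ induces an equivalence on $K(\AAA \otimes_k -)$.
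\end{proof}

\end{document}
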